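# Mixed Tate motives over algebraically closed fields: connectivity, universality and freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an algebraically closed field, for example $\mathbb C$. We prove unconditionally that the derived Hopf algebra of mixed Tate motives over $F$ has no cohomology in positive degrees, that the motivic Lie coalgebra is spanned by multiple polylogarithms, and that it is cofree modulo weight one. In particular, the $K(\pi,1)$ conjecture for $F$ is equivalent to Beilinson–Soulé vanishing.

## 1. Introduction

For a field $F$, let $A(F)=\bigoplus_{n\ge0}R\Gamma(F,\mathbb Q(n))$. This is a commutative dg algebra with a second grading by the weight $n$. Iwanari [I1, I2] attaches a derived motivic Galois group to mixed Tate motives and identifies it with the $\mathbb G_m$-equivariant bar construction of $A(F)$. The basic questions are whether this is an ordinary group, and which group it is.

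Let $(\operatorname{Sym}E,d)$ be the minimal model of $A(F)$, with $E^i_n$ the generators of degree $i$ and weight $n$. Then $H^*(\operatorname{Bar}A(F))\cong\operatorname{Sym}(E[1])$. The space $\mathcal L(F)=E^1$ is the motivic Lie coalgebra, and $\mathcal L_1(F)=F^\times_{\mathbb Q}$. Three conjectures describe the expected answer.

* **The $K(\pi,1)$ conjecture** (Bloch–Kriz [BK], Kriz–May [KM]) says that $E=E^1$. The half $E^{\le0}=0$ is equivalent to Beilinson–Soulé vanishing (BS): $H^i(F,\mathbb Q(n))=0$ for $i\le0<n$. The half $E^{\ge2}=0$ is a separate problem.
* **Universality** (Goncharov [G2]) says that $\mathcal L(F)$ is spanned by multiple polylogarithms, that is, by iterated integrals on the punctured line.
* **Freeness** (Goncharov [G1, G2]) says that $\bar{\mathcal L}(F)=\mathcal L(F)/\mathcal L_1(F)$ is cofree. Goncharov further predicts that the cogenerators are the classical polylogarithms.

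**Previous results.** For algebraic extensions of $\mathbb Q$, $\mathbb F_p$ and $\mathbb F_p(t)$, motivic cohomology of positive weight lies in degree one (Borel, Quillen, Harder). This gives the $K(\pi,1)$ property and cofreeness at once. Universality for number fields was proved in 2026 by Kupers, Rudenko and Sierra [KRS2].

For general fields, the results known to me concern small weights or degrees near the top: see [Su] for weight two, [KRS1] for weight three, and [Ru] for the degree next to Milnor K-theory. There is important progress towards freeness in [CGRR] and [CRR], where it remains a conjecture. For the category of all motives, connectivity of the Hopf algebra is a theorem of Ayoub [Ay], but this property does not pass to subcategories.

**New results.** Call $F$ *radically closed* if every polynomial $X^m-a$, $a\in F$, splits in $F$. Algebraically closed fields of any characteristic qualify.

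**Theorem A.** *Let $F$ be radically closed. Then:*

1. *$E^i=0$ for $i\ge2$. Equivalently, $H^i(\operatorname{Bar}A(F))=0$ for $i>0$.*
2. *$\mathcal L(F)$ is spanned by the iterated integrals $I(a_0;a_1,\dots,a_n;a_{n+1})$ with all $a_i\in F$.*
3. *$\bar{\mathcal L}(F)$ is a cofree Lie coalgebra.*

No conjecture is assumed in Theorem A. Write DTM for the triangulated category of Tate motives and, under BS, MTM for its heart [Le].

**Corollary B.** *Let $F$ be radically closed and satisfy BS. Then its derived Tate motivic Galois group is an ordinary group scheme, $D^b(\mathrm{MTM}(F))\simeq \mathrm{DTM}(F)$, and*
$$\operatorname{Ext}^i_{\mathrm{MTM}(F)}(\mathbb Q,\mathbb Q(n))\cong K_{2n-i}(F)^{(n)}_{\mathbb Q}.$$
*For $n\ge2$ these groups are computed by the complex, starting in degree one,*
$$B_n\to B_{n-1}\otimes F^\times_{\mathbb Q}\to\dots\to B_2\otimes\Lambda^{n-2}F^\times_{\mathbb Q}\to\Lambda^nF^\times_{\mathbb Q},\qquad B_m=\ker(\mathcal L_m\to\Lambda^2\bar{\mathcal L}).$$

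**Corollary C.** *Let $k$ be any perfect field such that $\bar k$ satisfies BS. Then the triangulated category of Artin–Tate motives over $k$ is the bounded derived category of its heart.*

**Theorem D.** *For every infinite field, $E^i_n=0$ when $i\ge2$ and $n\le5$.*

I do not prove BS, nor that $B_m$ is spanned by classical polylogarithms. I also do not prove Theorem A for fields that are not radically closed.

**Method.** There are two main steps. First, the depth-graded coalgebra of polylogarithms on tori becomes cofree after discarding the part where weight equals depth. Over a field that part has lower depth, by translation invariance. Since quotients of cofree coalgebras are cofree, we never need to know the relations among polylogarithms. Second, the rank filtration shows that K-theory modulo the action of units supplies no other generators in positive degrees.

The cobracket and depth filtration are Goncharov's. The link between polylogarithms on tori and Steinberg modules is due to Charlton, Radchenko and Rudenko [CRR], and §3 proves a variant of their structure theorem. The rank filtration is due to Rognes [Ro]. The use of hyperplane configurations to describe Chern classes goes back to [BMS].

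## 2. Iterated integrals

In this section $F$ is any infinite field. We carry out the usual construction of motivic iterated integrals in a way that does not require BS.

Schemes are connected, smooth and affine over $F$, or filtered limits of such, to which functors are extended by colimits. Tensor products of dg algebras are derived. Lie coalgebras are over $\mathbb Q$ and positively graded. We write $\operatorname{coLie}$ for the cofree one, and $\mathrm{CE}$ for the Chevalley–Eilenberg complex.

Put $A(X)=\bigoplus_{n\ge0}R\Gamma(X,\mathbb Q(n))$ and $L(X)=QA(X)[1]$, where $Q$ denotes derived indecomposables. The quadratic part of the differential of a minimal model makes $\mathcal L(X)=H^0L(X)$ a Lie coalgebra, functorially in $X$. We have $\mathcal L_1(X)=\mathcal O(X)^\times_{\mathbb Q}$. Let $\mathfrak g(X)$ be the graded dual Lie algebra.

**Lemma 2.1.** *Let $f\in\mathcal O(X)$ cut out a smooth connected divisor $D$. There is a Lie coalgebra map $\mathrm{sp}_f:\mathcal L(X\setminus D)\to\mathcal L(D)$, natural in $(X,f)$, which kills $f$ and extends the restriction $\mathcal L(X)\to\mathcal L(D)$. The image of its dual commutes with $\operatorname{ord}_D\in\mathfrak g_1(X\setminus D)$.*

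*Proof.* Let $i,j$ be the closed and open immersions. The algebra $\Psi=\bigoplus_nR\Gamma(D,i^*j_*\mathbb Q(n))$ receives natural maps from $A(D)$ and $A(X\setminus D)$, which agree on $A(X)$. By purity $\Psi\simeq A(D)\otimes\Lambda[f]$, with $f$ in degree and weight one. Its Lie coalgebra is therefore the direct sum $\mathcal L(D)\oplus\mathbb Qf$. Project to the first summand. The coefficient of $f$ gives the functional $\operatorname{ord}_D$. ∎

Let $S\subset\mathcal O(X)$ be a finite set whose distinct elements differ by units. Put $U=\mathbb A^1_X\setminus S$, with coordinate $t$. For $b\in S$, let $e_b=\operatorname{ord}_{t=b}$, and let $s_b:\mathfrak g(X)\to\mathfrak g(U)$ be dual to $\mathrm{sp}_{t-b}$. We use the same notation for evaluation at a section $b$ of $U$. This is compatible with adding $b$ to $S$.

**Lemma 2.2.** *The map $H^iL(X)\to H^iL(U)$ is bijective for $i\ne0$, and there is an exact sequence*
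$$0\to\operatorname{Lie}(e_a:a\in S)\to\mathfrak g(U)\to\mathfrak g(X)\to0$$
*with free kernel. If $b\in S$ and $\sigma$ has weight at least two, then $s_b\sigma$ is the unique lift of $\sigma$ of that weight commuting with $e_b$.*

*Proof.* By the Gysin sequence, $A(U)$ is a free $A(X)$-module on $1$ and the classes $t-a$. So $A(U)\otimes_{A(X)}\mathbb Q$ is the square-zero algebra $\mathbb Q\oplus\mathbb Q^S[-1]$, with second summand of weight one. Hence the cofibre of $L(X)\to L(U)$ is $\operatorname{coLie}(\mathbb Q^S)$, in degree zero. The construction in Lemma 2.1 gives a retraction of this map. Uniqueness holds because a generator of a free Lie algebra spans its own centralizer. ∎

Put $p_{bc}=s_c-s_b$. Define $I(b;a_1,\dots,a_n;c)\in\mathcal L_n(X)$ by letting its value on $\sigma$ be the coefficient of $e_{a_1}\cdots e_{a_n}$ in $p_{bc}\sigma$. Equivalently, it is $\mathrm{sp}_{t-c}\eta-\mathrm{sp}_{t-b}\eta$ for any $\eta\in\mathcal L_n(U)$ restricting to that coefficient on the free Lie algebra. It is independent of $S$ and commutes with base change. We need four properties.

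**(I1)** We have $I(b;w;c)=I(b';w;c)-I(b';w;b)$. Also $I(b;a;c)=(c-a)/(b-a)$, with vanishing factors replaced by $1$. In weight at least two, $I$ vanishes if all its letters are equal. In those weights it is invariant under affine changes of $t$, by the uniqueness in Lemma 2.2.

**(I2)** Goncharov's formula holds:
$$\delta I(a_0;w;a_{n+1})=\sum_u I(a_0;w/u;a_{n+1})\wedge I(a_i;u;a_j).$$
Here $u=(a_{i+1},\dots,a_{j-1})$ runs over the nonempty proper segments of $w$, and $w/u$ is $w$ with $u$ deleted. Indeed, for $p=p_{bc}$,
$$p[\sigma,\tau]=[s_b\sigma,p\tau]-[s_b\tau,p\sigma]+[p\sigma,p\tau],\qquad [s_b\sigma,e_a]=[e_a,p_{ba}\sigma].$$
Take the coefficient of $w$.

**(I3)** Suppose $F$ contains $N$ distinct $N$-th roots of unity, exactly $k\ge1$ of the $a_i$ are nonzero, and their $N$-th powers, together with $0$ and $1$, have unit differences. Then
$$I(0;a_1^N,\dots,a_n^N;1)=N^{n-k}\sum_{\epsilon\in\mu_N^k}I(0;\epsilon a;1),$$
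where $\epsilon$ multiplies the nonzero letters. For $n=1$ use (I1). For $n\ge2$, the map $t\mapsto t^N$ sends $e_0$ to $Ne_0$ and $e_{\epsilon a}$ to $e_{a^N}$. It preserves $s_1$, and it preserves $s_0$ by uniqueness.

**(I4)** If $0\in S$, the element $I(0;w;t)\in\mathcal L(U)$ restricts on $\operatorname{Lie}(e_a)$ to the coefficient of $w$. Indeed, it is defined using $U\times_XU\to U$. For $\sigma\in\operatorname{Lie}(e_a)$, the other projection sends $s_t\sigma$ to $\sigma$ and $s_0\sigma$ to $0$.

A *tower* is a scheme obtained from $\operatorname{Spec}F$ by repeatedly passing from $X$ to $U$. For a tower or a limit of towers, Lemma 2.2 gives $H^iL(X)=H^iL(F)$ for $i\neq0$. Moreover, the *symbol*, given by iterated cobrackets, is injective:
$$\mathcal L(X)/\mathcal L(F)\hookrightarrow\operatorname{coLie}\big((\mathcal O(X)^\times/F^\times)_{\mathbb Q}\big).$$
This holds because, for a tower, the kernel of $\mathfrak g(X)\to\mathfrak g(F)$ is generated in weight one. Every affine hyperplane complement becomes a tower after removing more hyperplanes: remove the vertical hyperplanes through the pairwise intersections of the nonvertical ones, and use induction on the dimension.

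Now let $a\in F^n$ have $k$ nonzero entries, with $0<k<n$. A *deformation* of $a$ is a tuple $y\in F(z)^n$ with $y(0)=a$ and the same zero entries, whose nonzero entries are distinct from each other and from $1$.

**Lemma 2.3.** *The element $J(a)=\mathrm{sp}_zI(0;y;1)\in\mathcal L_n(F)$ is independent of the deformation. If no $a_i$ equals $1$, then $J(a)=I(0;a;1)$.*

*Proof.* Let $S\subset F(z)$ be finite, and let $\bar S$ be the set of its finite values at $z=0$. Form $U=\mathbb A^1\setminus S$ over a small punctured neighbourhood of $z=0$. Dualizing $\mathrm{sp}_z$ gives a map
$$\iota:\mathfrak g(\mathbb A^1_F\setminus\bar S)\to\mathfrak g(U),\qquad \iota(e_{\bar c})=\sum_{c(0)=\bar c}e_c .$$
Suppose $b$ is regular at $0$ and no other element of $S$ takes the value $b(0)$. After adding $b$ to $S$ we have $\iota(e_{b(0)})=e_b$. So uniqueness in Lemma 2.2 gives, in weights at least two,
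$$\mathrm{sp}_{t-b(0)}\,\mathrm{sp}_z=\mathrm{sp}_z\,\mathrm{sp}_{t-b}.\tag{2.1}$$
Taking $S=\{0,1,y_1,\dots,y_n\}$ and $b=0,1$, and using the formula for $\iota$, proves the last assertion.

In general, put $\eta=I(0;a+t(y-a);1)$. It is defined off a set $S$ consisting of $0$ and of functions with a pole at $z=0$. So $\mathrm{sp}_z\eta$ lies in $\mathcal L_n(\mathbb G_m)=\mathcal L_n(F)$. Applying (2.1) with $b=1$ and $b=0$ gives
$$\mathrm{sp}_zI(0;y;1)=\mathrm{sp}_z\,\mathrm{sp}_t\,\eta .$$
By naturality, $\mathrm{sp}_t\eta$ is the pullback along $w=y-a$ of $\eta'=\mathrm{sp}_tI(0;a+tw;1)$. The element $\eta'$ lives on the tower in $\mathbb A^k$ defined by $w_i\ne w_j$ when $a_i=a_j$, and $w_i\ne0$ when $a_i=1$.

Iterating (I2), each letter contributes one factor to every word of the symbol. A zero letter contributes a monomial in the $a_j+tw_j$, which specializes to a constant. Since $k<n$, the symbol of $\eta'$ vanishes. So $\eta'$ is a constant depending only on $a$. ∎

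For $n\ge2$, let $\mathcal P_n\subset\mathcal L_n(F)$ be the span of the $J(a)$. Let $D_k\mathcal P_n$ be the span of those with at most $k$ nonzero entries. Thus $\mathcal P_n=D_{n-1}\mathcal P_n$.

**Lemma 2.4.** *(a) $\mathcal P_n$ lies in the span of the iterated integrals with arguments in $F$.*

*(b) If $X$ is an affine hyperplane complement, $\eta\in\mathcal L_n(X)$ and $p,q\in X(F)$, then $\eta(p)-\eta(q)\in\mathcal P_n$.*

*Proof.* For $S\subset F$ and $\eta\in\mathcal L_n(\mathbb A^1\setminus S)$, the difference $\mathrm{sp}_{t-c}\eta-\mathrm{sp}_{t-b}\eta$ is by definition a combination of elements $I(b;w;c)$ with letters in $S$. For (a), apply this to a linear deformation of $a$, comparing $z=0$ with a general point.

For (b), restrict to the line through $p$ and $q$. We obtain elements $I(b;w;c)$ with $b,c$ not among the letters. Translate so that one letter is $0$. By (I1) and Lemma 2.3, the element is then $0$ or $J(w/c)-J(w/b)$. ∎

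## 3. Polylogarithms on tori

In §§3–4, $F$ is radically closed and $\mu\subset F^\times$ is its group of roots of unity. For a $\mathbb Q$-vector space $W$ of dimension $d$, put
$$Y_W=\operatorname{Spec}F[x^v:v\in W]\big[(1-\zeta x^v)^{-1}:v\ne0,\ \zeta\in\mu\big].$$
Let $H\subset W$ be a hyperplane and $w\notin H$. Factoring binomials shows that $Y_W$ is a limit of punctured lines over $Y_H$, with coordinates $t=x^{w/N}$ and punctures in $\{0\}\cup\mu x^H$. So $Y_W$ is a limit of towers. By unique factorization,
$$\mathcal U(W):=(\mathcal O(Y_W)^\times/F^\times)_{\mathbb Q}=W\oplus\bigoplus_{\text{lines }\ell\subset W}\mathcal D(\ell),$$
where $W$ is the space of monomials and $\mathcal D(\ell)$ is spanned by the $x^{-v/2}(1-\zeta x^v)$ with $0\ne v\in\ell$. Let
$$r_H:\operatorname{coLie}\mathcal U(W)\to\operatorname{coLie}\big(\mathcal U(W)/\mathcal U(H)\big)$$
be the projection. By Lemma 2.2, the symbol followed by $r_H$ identifies $\mathcal L(Y_W)/\mathcal L(Y_H)$ with the target.

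These cofree coalgebras are graded by the multiset of lines occurring in a word. Call a word *independent of depth $k$* if it has $k$ letters outside $W$, and their lines are linearly independent.

A *basic element* of depth $k\ge1$ and support $W'$ is an element $I(0;a_1,\dots,a_n;1)\in\mathcal L(Y_W)$ whose nonzero letters are $\zeta_1x^{v_1},\dots,\zeta_kx^{v_k}$, with $v_1,\dots,v_k$ a basis of $W'$. The monomials $x^v$ are basic of depth zero. Let $\mathcal F(W)$ be the span of the basic elements, filtered by the spans $D_k\mathcal F(W)$ of those of depth at most $k$.

In (I2), write $I(a_i;u;a_j)=I(0;u;a_j)-I(0;u;a_i)$ and rescale. For $\xi$ basic with support $W'$, this gives
$$\delta\xi=\sum\pm\,\xi_1\wedge\xi_2+\sum\pm\,\xi'\wedge x^v.\tag{3.1}$$
Here all terms are basic, the supports of $\xi_1$ and $\xi_2$ have direct sum $W'$, the support of $\xi'$ is $W'$, and $v\in W'$. By induction, the symbol of $\xi$ is a combination of independent words with letters in $\mathcal U(W')$.

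For $W\ne0$, let $\mathcal G(W)$ be the space of depth $d$ components of symbols of elements of $\mathcal F(W)$. Put $\mathcal G(0)=0$.

**Lemma 3.1.** *We have $\mathcal F(W)/D_{d-1}\mathcal F(W)\cong\mathcal G(W)$. For every hyperplane $H$, the map $r_H$ sends $\mathcal G(W)$ isomorphically onto the span of the independent words of depth $d$ in its target.*

*Proof.* We first show that $\mathcal F(W)$ contains no nonzero constant. Let $\xi$ be a combination of basic elements of weight $n$, with exponents in a lattice $\Lambda$. Choose $N>1$ congruent to $1$ modulo a sufficiently divisible integer. Then $N$ is invertible in $F$, we have $\zeta^N=\zeta$ for all roots of unity involved, and the exponents of each term are part of a basis of $\Lambda/N\Lambda$.

The scheme $Y_W$ has automorphisms $[N]:x^v\mapsto x^{Nv}$ and $\chi:x^v\mapsto\chi(v)x^v$, for $\chi\in\operatorname{Hom}(W,\mu)$. Let $\chi$ run through chosen extensions of the characters $\Lambda\to\mu_N$. Then (I3) gives
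$$[N]^*\xi=N^n\cdot N^{-d}\sum_\chi\chi^*\xi .$$
If $\xi$ is constant, then $\xi=N^n\xi$, so $\xi=0$.

Next let $\xi\in\mathcal L(Y_W)$ have a symbol made of independent words. Its image under $r_H$ is a combination of words in letters $t$ and $t-a$, whose letters $t-a$ belong to independent lines. By (I4), each such word is the image of a basic element $I(0;a_1,\dots,a_n;t)$ of the same depth. Subtracting these leaves an element of $\mathcal L(Y_H)$ whose symbol is again made of independent words.

By induction on $d$, it follows that $\xi\in\mathcal F(W)+\mathcal L(F)$. If the image under $r_H$ has no depth $d$ component, the same argument gives $\xi\in D_{d-1}\mathcal F(W)+\mathcal L(F)$. Together with the absence of constants, this proves both injectivity statements. The elements $I(0;a_1,\dots,a_n;t)$ give the surjectivity of $r_H$. ∎

Following [MNP, CRR], a *VB-module* is a functor from finite-dimensional $\mathbb Q$-spaces and isomorphisms to $\mathbb Q$-spaces. These form a symmetric monoidal category, with
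$$(M\otimes N)(W)=\bigoplus_{W=W_1\oplus W_2}M(W_1)\otimes N(W_2).$$
By (3.1), $W\oplus\bigoplus_{W'\subset W}\mathcal G(W')$ is a Lie subcoalgebra of $\operatorname{coLie}\mathcal U(W)$. Dividing by $W$ makes $\mathcal G$ a Lie coalgebra in VB-modules. It is graded by $j$, where $\mathcal G^j(W)$ is the part of weight $\dim W+j$.

**Lemma 3.2.** *(a) For a hyperplane $H$, the iterated cobracket, followed by projection, identifies $\mathcal G(W)$ with the span of the cofree Lie words $[\xi_1|\cdots|\xi_d]$ with $\xi_i\in\mathcal G(\ell_i)$, $W=\bigoplus\ell_i$ and all $\ell_i\not\subset H$.*

*(b) There is a natural isomorphism $\mathcal G^j(W)\cong\mathcal G^0(W)\otimes\operatorname{Sym}^jW$. It respects cobrackets, via $\operatorname{Sym}(W_1\oplus W_2)=\operatorname{Sym}W_1\otimes\operatorname{Sym}W_2$.*

*Proof.* By Lazard elimination, in the free Lie algebra on $\lambda$ and elements $e_a$, the ideal generated by the $e_a$ is free on the $\operatorname{ad}(\lambda)^je_a$. Dualize this with $\lambda$ spanning $(W/H)^*$, and apply Lemma 3.1 to $W$ and to each $\ell_i$. This proves (a).

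For $\lambda\in W^*$, contracting the second sum of (3.1) with $\lambda$ gives $\partial_\lambda:\mathcal G^j\to\mathcal G^{j-1}$. It is dual, up to sign, to $\operatorname{ad}\lambda$, so it is a coderivation. Viewing $\operatorname{Sym}W$ as polynomials on $W^*$, the map
$$\xi\mapsto\big(\lambda\mapsto\partial_\lambda^j\xi/j!\big)$$
therefore respects cobrackets. For a line it is bijective, by the description through $\operatorname{ad}(\lambda)^je_a$. By (a), applied to $\mathcal G$ and to $\mathcal G^0$, it is bijective for all $W$. ∎

## 4. Cofreeness

Let $\Phi$ be a functor from the poset of nonzero subspaces of $W$ to $\mathbb Q$-spaces. Define a chain complex by
$$T_r(\Phi)=\bigoplus_{0\ne V_0\subsetneq\dots\subsetneq V_r=W}\Phi(V_0),$$
with differential the alternating sum of the maps omitting $V_i$ for $i<r$. The case $j=1$ of the next lemma goes back to Lusztig [Lu].

**Lemma 4.1.** *For $j\ge1$, the homology of $T(\operatorname{Sym}^j)$ is concentrated in degree $d-1$.*

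*Proof.* Assume $d\ge2$, and extend every $\Phi$ by $\Phi(0)=0$. For a set $\mathcal A$ of hyperplanes, let $\check C(\mathcal A;\Phi)$ be the Čech complex with degree $r$ term
$$\bigoplus_{I\subset\mathcal A,\ |I|=r}\Phi(H_I),\qquad H_I=\bigcap_{H\in I}H,\quad H_\emptyset=W.$$

When $\mathcal A$ consists of all hyperplanes, $\check C(\mathcal A;\Phi)$ and $T(\Phi)$ have the same homology. Indeed, both are exact in $\Phi$, commute with sums and have the same $H_0$. Both have no higher homology on the projective generators $P_V$, given by $P_V(V')=\mathbb Q$ for $V'\supset V$ and $0$ otherwise. So both compute the derived functors of $H_0$. It therefore suffices to treat a cofinal family of finite sets $\mathcal A$.

Put $\Phi_j(V)=\operatorname{Sym}^jV$ for $V\ne0$ and $j\ge0$. Let $\mathcal A$ be finite with intersection zero. Choose $H=\ker h$ containing no nonzero $H_I$. For each $V=H_I$ and $j\geq1$, the sequence
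$$0\to\Phi_j(V\cap H)\to\Phi_j(V)\xrightarrow{\partial_h}\Phi_{j-1}(V)\to0$$
is exact. Hence $\check C(\mathcal A\cup\{H\};\Phi_j)\simeq\check C(\mathcal A;\Phi_{j-1})$.

Adding $j$ such hyperplanes in succession gives $\mathcal A'\supset\mathcal A$ with $\check C(\mathcal A';\Phi_j)\simeq\check C(\mathcal A;\Phi_0)$. The latter is the augmented chain complex, shifted by one, of the simplicial complex $\{I:H_I\ne0\}$. By Folkman's theorem [Fo], that complex has reduced homology only in dimension $d-2$. ∎

**Proposition 4.2.** *The Lie coalgebra $\mathcal G^+=\mathcal G/\mathcal G^0$ has $H^i\mathrm{CE}(\mathcal G^+)=0$ for $i\ge2$.*

*Proof.* We first treat $\mathcal G^0$. This is a form of the Koszul property of Steinberg modules [MNP].

Fix a hyperplane $H$. For a monomial $\xi_1\wedge\dots\wedge\xi_m$ in $\mathrm{CE}(\mathcal G^0)(W)$, with $\xi_i\in\mathcal G^0(W_i)$, let $W'$ be the sum of the $W_i$ contained in $H$, and $W''$ the sum of the others. Each term of the differential either preserves $(W',W'')$ or enlarges $W'$. Filter by $\dim W'$.

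By Lemma 3.2(a), the graded piece for $(W',W'')$ is $\mathrm{CE}(\mathcal G^0)(W')$ tensored with a sum of multilinear parts, in $\dim W''$ letters, of the CE complex of a cofree Lie coalgebra. It is acyclic unless $\dim W''=1$. So multiplication gives a quasi-isomorphism
$$\bigoplus_{\ell\not\subset H}\mathrm{CE}(\mathcal G^0)(H)\otimes\mathcal G^0(\ell)[-1]\longrightarrow\mathrm{CE}(\mathcal G^0)(W).$$

By induction, the cohomology $\mathcal S(W)$ of $\mathrm{CE}(\mathcal G^0)(W)$ lies in the top degree $d$. The projection $\mathrm{CE}(\mathcal G^0)\to\mathcal S$ is thus a quasi-isomorphism of algebras. Iterating also shows that $\mathcal S(W)=\bigoplus\bigotimes_i\mathcal G^0(\ell_i)$, summed over the splittings of any fixed complete flag. Refining a partial flag $V_\bullet$ to a complete one, we see that multiplication gives
$$\bigoplus_{\text{splittings }(W_i)\text{ of }V_\bullet}\mathcal S(W_0)\otimes\dots\otimes\mathcal S(W_r)\ \cong\ \mathcal S(W).\tag{4.1}$$

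The algebra $\mathrm{CE}(\mathcal G)$ is semifree over $\mathrm{CE}(\mathcal G^0)$, and
$$\mathrm{CE}(\mathcal G^+)=\mathrm{CE}(\mathcal G)\otimes_{\mathrm{CE}(\mathcal G^0)}\mathbb Q.$$
By Lemma 3.2(b), the $j$-th graded part of $\mathrm{CE}(\mathcal G)$ is quasi-isomorphic to the $\mathcal S$-module $M_j(W)=\mathcal S(W)\otimes\operatorname{Sym}^jW$. So the $j$-th graded part of $\mathrm{CE}(\mathcal G^+)$ is computed by the normalized bar complex $B(M_j,\mathcal S,\mathbb Q)$.

For $j\ge1$, (4.1) identifies the value of this complex at $W$ with $\mathcal S(W)\otimes T(\operatorname{Sym}^j)$, where $T_r$ sits in cohomological degree $d-r$. By Lemma 4.1 its cohomology lies in degree one. ∎

We use three standard facts about positively graded Lie coalgebras $\mathcal C$. Write $H^*(\mathcal C)$ for $H^*\mathrm{CE}(\mathcal C)$.

**(F1)** If $H^2(\mathcal C)=0$, then $\mathcal C$ is cofree and $H^{\ge2}(\mathcal C)=0$. Indeed, a projection $\mathcal C\to H^1(\mathcal C)$ induces $\mathcal C\to\operatorname{coLie}H^1(\mathcal C)$, which is bijective by induction on the weight. The same proof applies to VB-modules after restricting to the subspaces of a fixed $W$ and forgetting the group actions. In that case it shows that the canonical map $\operatorname{gr}\mathcal C\to\operatorname{coLie}H^1(\mathcal C)$, for the coradical filtration, is an isomorphism.

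**(F2)** A quotient of a cofree Lie coalgebra is cofree. This is the Shirshov–Witt theorem in the form that closed subgroups of free prounipotent groups are free [LM].

**(F3)** If $\mathcal C$ has a coalgebra filtration, finite in each weight, then vanishing of $H^i(\operatorname{gr}\mathcal C)$ in a given weight implies the same for $\mathcal C$.

**Proposition 4.3.** *Suppose $\mathcal P_m=\mathcal L_m(F)$ for $2\le m<n$. Then the subcoalgebra $\mathcal P=\bigoplus_{2\le m\le n}\mathcal P_m$ of $\bar{\mathcal L}(F)$ has $H^i(\mathcal P)=0$ for $i\ge2$ in all weights at most $n$.*

*Proof.* For a VB-module $M$, let $\Gamma M$ be the colimit of $M(W)$ over the groupoid of pairs $(W,\alpha)$ with $\alpha\in\operatorname{Hom}(W,F^\times)$. The functor $\Gamma$ is right exact and symmetric monoidal.

Filter $\Gamma\mathcal G^+$ by the images of the coradical filtration of $\mathcal G^+$. By Proposition 4.2 and (F1), the associated graded is a quotient of $\operatorname{coLie}(\Gamma H^1(\mathcal G^+))$. By (F2), (F3) and (F1), the Lie coalgebra $\Gamma\mathcal G^+$ is cofree.

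Fix $(W,\alpha)$. For a basic element $\xi=I(0;a;1)$ whose weight exceeds its depth, put $\mathrm{ev}_\alpha\xi=J(\alpha(a))$, where $\alpha(\zeta x^v)=\zeta\alpha(v)$.

Any finite collection of basic elements and relations among them is defined on an open subset $Y$ of a torus $\operatorname{Spec}F[\Lambda]\subset\mathbb A^d$. Choose a line $\gamma(z)$ meeting $Y$, with $\gamma(0)=\alpha|_\Lambda$. Then
$$\mathrm{sp}_z\gamma^*:\mathcal L(Y)\to\mathcal L(F)$$
is a Lie coalgebra map, and it agrees with $\mathrm{ev}_\alpha$ by Lemma 2.3. So $\mathrm{ev}_\alpha$ respects linear relations. By Lemma 3.1 it induces maps $\mathcal G^{m-d}(W)\to\operatorname{gr}^D_d\mathcal P_m$ for $m>d$. These assemble to
$$\phi:(\Gamma\mathcal G^+)_{\le n}\to\operatorname{gr}^D\mathcal P.$$
It is surjective because $F^\times$ is divisible, so that any elements of $F^\times$ are the values of some $\alpha$ on a basis.

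Now apply $\mathrm{sp}_z\gamma^*$ to (3.1). There are three kinds of factors.

* A factor of weight one dies in $\bar{\mathcal L}(F)$.
* Any other factor whose weight exceeds its depth goes to its value under $\mathrm{ev}_\alpha$.
* A factor with weight and depth both equal to $m$, where $2\le m<n$, goes into $\mathcal L_m(F)=D_{m-1}\mathcal P_m$. So its depth drops.

Hence $D$ is a coalgebra filtration on $\mathcal P$, and $\phi$ respects cobrackets. In weights at most $n$, the coalgebra $\operatorname{gr}^D\mathcal P$ therefore agrees with the quotient $\Gamma\mathcal G^+/\ker\phi$. Apply (F2) and (F3). ∎

## 5. K-theory modulo units

Here $F$ is any infinite field. Put
$$\bar A=A(F)\otimes_{\Lambda F^\times_{\mathbb Q}}\mathbb Q=\operatorname{Sym}(E_{\ge2}),$$
where the subscript refers to weight.

**Proposition 5.1.** *Let $n\ge2$. The projection to indecomposables $H^i(\bar A_n)\to E^i_n$ is zero for $i\ge2$, and has image in $\mathcal P_n$ for $i=1$.*

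Let $\mathcal V(R)$ be the groupoid of finite free $R$-modules under direct sum. Let $B^2\mathcal V(R)$ be Segal's double bar construction. It is a pointed bisimplicial groupoid whose $(p,q)$-simplices are $p\times q$ arrays of modules. Faces add adjacent rows or columns, or discard outer ones. A superscript $\le n$ denotes the part of total rank at most $n$. We use the following known results.

**(K1)** For smooth $X$ there is a natural equivalence of $E_\infty$-rings $K(X)_{\mathbb Q}\simeq\bigoplus_nA_n(X)[2n]$. It expresses $KGL_{\mathbb Q}$ as the free algebra over rational motivic cohomology on an invertible Bott element [CD, Cor. 14.2.17].

**(K2)** The algebra $A(X\times GL_m)$ is freely generated over $A(X)$ by classes of weight $r$ and degree $2r-1$, for $1\le r\le m$ [Pu].

**(K3)** The quotient $B^2\mathcal V(F)^{\le N}/B^2\mathcal V(F)^{\le N-1}$ has reduced homology $H_{*-2N}(GL_N(F);\mathrm{St}\otimes\mathrm{St})$, where $\mathrm{St}$ is the Steinberg module. This is the computation of $E_2$-homology in [GKRW]. In particular the homology vanishes below degree $2N$.

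*Proof of Proposition 5.1.* We work with functors on the category of localizations $R$ of smooth factorial $F$-algebras. Write $K$ for rational K-theory and $\tilde C$ for reduced rational chains.

**Step 1: a natural class.** Put $\bar K(R)=K(R)\otimes_{\mathbb Q[BR^\times]}\mathbb Q$. By (K1),
$$QK(R)=\bigoplus_{m\ge1}L_m(R)[2m-1].$$
The algebra $\mathbb Q[BR^\times]$ is free on $R^\times_{\mathbb Q}[1]$. Since $\operatorname{Pic}R=0$, this complex maps isomorphically to the summand $m=1$. So the summands $m\ge2$ map isomorphically to $Q\bar K(R)$. We obtain a natural map
$$\bar K(R)\to L_n(R)[2n-1]$$
that kills the unit. For $R=F$, the group $K_1(F)_{\mathbb Q}$ has pure weight one. Hence $\bar K(F)\simeq\bigoplus_m\bar A_m[2m]$, and on $\bar A_n$ our map is the projection in the statement.

Let $\mathcal Z(R)$ be obtained from $B^2\mathcal V(R)$ by identifying morphisms that differ by a common scalar in $R^\times$. This is the pointed homotopy quotient by $BR^\times$, acting by tensor product. The canonical equivariant map $\tilde C(B^2\mathcal V)\to K[2]$ gives a natural transformation
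$$\Theta:\tilde C(\mathcal Z)\to\bar K[2]\to L_n[2n+1].$$

**Step 2: reduction to rank at most $n$.** By Segal's theorem, $|B^2\mathcal V(F)|$ is the infinite loop space of the double suspension of the K-theory spectrum. Its rational homology is $\operatorname{Sym}(\pi_*K(F)[2])$, and the map to $\pi_*K(F)[2]$ is the projection to $\operatorname{Sym}^1$.

Multiplication by $2$ on the spectrum is $BF^\times$-equivariant, and it acts by $2^r$ on $\operatorname{Sym}^r$. So on the homotopy orbits of the fibre of $\tilde C(B^2\mathcal V(F))\to K(F)[2]$ it has only the eigenvalues $2^r$ with $r\ge2$. The connecting maps therefore vanish, and $\tilde H_*(\mathcal Z(F))\to\pi_*\bar K(F)[2]$ is surjective.

Homotopy orbits preserve connectivity. So by (K3), $\tilde H_m(\mathcal Z^{\le n}(F))\to\tilde H_m(\mathcal Z(F))$ is surjective for $m\le2n+1$. A class in $H^i(\bar A_n)$ has degree $2n+2-i$ in $\bar K(F)[2]$. For $i\ge1$ it therefore comes from $\mathcal Z^{\le n}(F)$.

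Let $\Pi$ be the cofibre of $\mathcal P_n\to\tau^{\ge0}L_n(F)$. Then $H^0\Pi=E^1_n/\mathcal P_n$, and $H^{i-1}\Pi=E^i_n$ for $i\ge2$. It suffices to prove that the composite
$$\tilde C(\mathcal Z^{\le n}(F))\xrightarrow{\ \Theta\ }L_n(F)[2n+1]\to\Pi[2n+1]\tag{5.1}$$
is null.

**Step 3: $\Theta$ vanishes once a vector is chosen.** Let $\mathcal V'(R)$ be the symmetric monoidal groupoid of pairs $(V,v)$, with $V$ free and $v$ a member of a basis, together with $(0,0)$. We claim that $\Theta$ is null on $(B^2\mathcal V')^{\le n}$ as a natural transformation.

In each bidegree, each component is $BP(R)$, where $P$ is a product of stabilizers of nonzero vectors in groups $GL_a$ with $a\le n$. As a variety, $P$ is a product of an affine space and groups $GL_{a-1}$. By (K2), $L_n(P^r)=L_n(F)$ for all $r$. By Yoneda, the complex of natural transformations from the chains on $BP$ to $L_n$ is
$$\operatorname{Tot}L_n(P^\bullet)\simeq L_n(F).$$

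Now map the groupoid $\mathrm{Fin}$ of finite sets to $\mathcal V'$ by $S\mapsto(R^S,\sum_{s}e_s)$. This is bijective on components, and finite groups are rationally acyclic. So restriction to $(B^2\mathrm{Fin})^{\le n}$ induces an equivalence on natural transformations to $L_n$. On $B^2\mathrm{Fin}$, the map $\Theta$ factors through the unit $\mathbb Q[2]\to\bar K[2]$, so it is null. This proves the claim.

**Step 4: a vector can be chosen.** For a finite-dimensional $F$-space $V$, put
$$\Omega(V)(R)=\{v\in V\otimes R: f(v)\in R^\times\text{ for all }0\ne f\in V^*\}/R^\times .$$
Thus $\Omega(V)$ is $\mathbb P(V)$ minus all $F$-rational hyperplanes, and $\Omega(0)=\operatorname{Spec}F$. It is a limit of towers that are hyperplane complements.

By Lemma 2.4(b), evaluation at a rational point of any finite stage gives a well-defined natural map $\mathcal L_n(\Omega(V))\to\mathcal L_n(F)/\mathcal P_n$. Let $\Pi(V)$ be the cofibre of the map from its kernel to $\tau^{\ge0}L_n(\Omega(V))$. By Lemma 2.2, $\Pi\to\Pi(V)$ is an equivalence. We obtain maps
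$$\rho:L_n(\Omega(V))\to\Pi,$$
coherently natural in $\Omega(V)$ and extending $L_n(F)\to\Pi$.

Define a bisimplicial groupoid $\mathcal X(R)$ as follows. An object is an array $\sigma=(V_{ij})$ of $F$-spaces, whose sum $V_\sigma$ has dimension at most $n$, together with a vector $v\in V_\sigma\otimes R$ representing a point of $\Omega(V_\sigma)$. A morphism is an $R$-linear map $cg$ carrying $v$ to $v'$, with $c\in R^\times$ and $g$ an $F$-linear isomorphism of arrays. Faces that discard summands project $v$.

Each component of $v$ in a nonzero $V_{ij}\otimes R$ is a member of a basis. So there is a commutative square, natural in $R$,
$$\begin{array}{ccc}\mathcal X(R)&\longrightarrow&B^2\mathcal V'(R)^{\le n}\\ \downarrow&&\downarrow\\ \mathcal Z^{\le n}(F)&\longrightarrow&\mathcal Z^{\le n}(R),\end{array}$$
whose left arrow sends $cg$ to the class of $g$. In each bidegree, the homotopy fibre of the left arrow over $\sigma$ is $\Omega(V_\sigma)(R)$. Thus $\mathcal X$ is the homotopy colimit of the representable functors $\Omega(V_\sigma)$ over the category of simplices of $\mathcal Z^{\le n}(F)$.

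By Yoneda, natural transformations from chains on $\mathcal X$ to $L_n$ form the complex $\operatorname{holim}_\sigma L_n(\Omega(V_\sigma))$. Consider, in the reduced versions, the maps
$$\operatorname{holim}_\sigma L_n(F)\to\operatorname{holim}_\sigma L_n(\Omega(V_\sigma))\xrightarrow{\ \rho\ }\operatorname{holim}_\sigma\Pi .$$
The restriction of $\Theta$ to $\mathcal Z^{\le n}(F)$ is a class on the left. By the square and Step 3, it dies in the middle. Its image on the right is (5.1), which is therefore null. ∎

## 6. Proofs of the main results

Let $M=\operatorname{Sym}(E_2\oplus\dots\oplus E_{n-1})\subset\bar A$. Then $\bar A_n/M_n=E_n$, so there is an exact sequence
$$H^i(\bar A_n)\to E^i_n\xrightarrow{\ d\ }H^{i+1}(M_n).\tag{6.1}$$

**Proof of Theorem A.** We show by induction on $n\ge2$ that $E^i_n=0$ for $i\ge2$, and that $E^1_n=\mathcal P_n$. Assume this in weights below $n$. Then Proposition 4.3 applies to $\mathcal P=\bigoplus_{2\le m\le n}\mathcal P_m$.

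Let $N\subset M$ be the ideal generated by the generators of degree at most zero. It is a dg ideal, since a decomposable monomial of degree at most one must contain such a generator. We have $M/N=\mathrm{CE}(\mathcal P_{<n})$.

Filter $N$ by its powers, and filter each quotient $N^r/N^{r+1}=(M/N)\otimes\operatorname{Sym}^r(E^{\le0}_{<n})$ by the weight of the second factor. In weight $n$ these filtrations are finite. The graded pieces are sums of complexes $\mathrm{CE}(\mathcal P)_m[s]$ with $m<n$ and $s\ge0$. By Proposition 4.3, $H^{\ge2}(N_n)=0$. Hence
$$H^i(M_n)=H^i(\mathrm{CE}(\mathcal P_{<n}))_n\qquad(i\ge2).$$
In weight $n$, the complex $\mathrm{CE}(\mathcal P_{<n})$ is $\mathrm{CE}(\mathcal P)$ with its degree one term $\mathcal P_n$ removed. So Proposition 4.3 shows that $H^{\ge3}(M_n)=0$, and that $d:\mathcal P_n\to H^2(M_n)$ is surjective.

For $i\ge2$, the first map of (6.1) is therefore surjective. By Proposition 5.1 it is zero, so $E^i_n=0$.

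For $i=1$, every element of $E^1_n$ differs from an element of $\mathcal P_n$ by an element of the image of $H^1(\bar A_n)$. That image lies in $\mathcal P_n$ by Proposition 5.1. So $E^1_n=\mathcal P_n$, which completes the induction.

Since $E_1=F^\times_{\mathbb Q}$ lies in degree one, this proves (1). Statement (2) follows from Lemma 2.4(a), and from (I1) in weight one. Finally, Proposition 4.3 now gives $H^2(\bar{\mathcal L}(F))=0$ in every weight, and (F1) gives (3). ∎

**Proof of Theorem D.** Use induction on $n\le5$. The complex $M_n$ is spanned by products of two generators, each of degree at most one. So $H^{\ge3}(M_n)=0$. Apply (6.1) and Proposition 5.1. ∎

**Proof of Corollary B.** If all generators of weight below $n$ have degree one, then the decomposables of weight $n$ have degree at least two. So $E^i_n=H^i(F,\mathbb Q(n))=0$ for $i\le0$. By induction and Theorem A, $A(F)\simeq\mathrm{CE}(\mathcal L(F))$, and its bar construction is concentrated in degree zero.

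By Spitzweck's theorem (see [I2, §6]), $\mathrm{DTM}(F)$ is the category of perfect graded $A(F)$-modules. For an algebra whose minimal model is generated in degree one, this is the bounded derived category of its heart [KM, Part IV]. The formula for Ext follows.

The displayed complex is a subcomplex of $\mathrm{CE}(\mathcal L(F))_n$, by the co-Jacobi identity. Filter both complexes by the number of factors of weight one. The graded pieces of the larger one are $\Lambda^rF^\times_{\mathbb Q}\otimes\mathrm{CE}(\bar{\mathcal L})_{n-r}$. So the inclusion is a quasi-isomorphism by Theorem A(3). ∎

**Proof of Corollary C.** By transfers, BS holds for all finite extensions of $k$. So the usual $t$-structure exists, and its heart consists of iterated extensions of Tate twists of Artin motives. By [BBD, 3.1.16], it suffices to show that each map $\alpha:X\to Y[i]$, with $X,Y$ in the heart and $i>0$, is killed by a monomorphism out of $Y$.

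Over $\bar k$ there is such a monomorphism, by Corollary B. By continuity, it descends to a monomorphism $f^*Y\to Y'$ killing $f^*\alpha$, for some finite extension $f:\operatorname{Spec}k'\to\operatorname{Spec}k$. The functor $f_*$ is $t$-exact, and $Y\to f_*f^*Y$ is split injective. So $Y\to f_*Y'$ is a monomorphism that kills $\alpha$. ∎
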